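\documentclass[12pt]{article}
\usepackage{amssymb, amsmath}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Cov{\mathrm{Cov}}
\def\qed{\hfill$\blacksquare$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The Edwards model for fractional Brownian motion in the whole subcritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct the Edwards polymer measure for fractional Brownian motion in $\R^d$, $d\geq2$, for every positive coupling constant and every Hurst parameter $H<\min\{2/d,3/(d+2)\}$. It has Varadhan's density if $dH<3/2$ and is singular otherwise. For all remaining $H<2/d$ the approximating measures escape to infinity.
\end{abstract}

\medskip
\noindent
\textbf{2020 AMS Classification:} 60G22, 60J55, 82D60, 82B28

\section{Introduction}

Fractional Brownian motion provides Gaussian models of polymer chains whose swelling is tuned by a single parameter. It is natural to ask for which values of this parameter an excluded volume interaction can be added. Let $B$ be the fractional Brownian motion in $\R^d$, $d\geq2$, with Hurst parameter $H\in(0,1)$. Thus $B_0=0$, and the coordinates of $B$ are independent centered Gaussian processes whose increments have variance $|t-s|^{2H}$. Edwards \cite{E65} weights a path by $\exp(-gL)$, where $g>0$ and $L$ is its self-intersection local time on $[0,T]$. With the heat kernel $p_\varepsilon(x)=(2\pi\varepsilon)^{-d/2}e^{-|x|^2/2\varepsilon}$ one sets
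\[
L_\varepsilon:=\int_0^Tdt\int_0^tds\,p_\varepsilon(B_t-B_s),\qquad L_{\varepsilon,c}:=L_\varepsilon-\E L_\varepsilon,
\]
and asks whether the probability measures
\[
d\mu_\varepsilon:=\frac{e^{-gL_\varepsilon}}{\E e^{-gL_\varepsilon}}\,d\P
\]
on $C([0,T];\R^d)$ converge as $\varepsilon\searrow0$. Here $\P$ is the law of $B$. By scaling, the effective coupling constant on a time scale $r$ is $gr^{2-dH}$, so the model is subcritical when $dH<2$.

For planar Brownian motion the limit was constructed by Varadhan \cite{V69}. For Brownian motion in $\R^3$ it was constructed by Westwater \cite{W80} and Bolthausen \cite{B93}, and there it is singular with respect to Wiener measure; see \cite{AKLN} and the references therein.

In the fractional case Hu and Nualart \cite{HN05}, extending work of Rosen \cite{R87}, proved that $L_\varepsilon$ converges in $L^2$ if $dH<1$, and that $L_{\varepsilon,c}$ has an $L^2$ limit $L_c$ if and only if $dH<3/2$. Hu, Nualart and Song \cite{HNS08} obtained integrability of $\exp(|L_c|^p)$, but for $dH\geq1$ only with exponents $p<1/2$. Grothaus, Oliveira, da Silva and Streit \cite{GOSS} showed that $\exp(-gL_c)$ is integrable when $dH=1$ and $g$ is small, and this is the setting of the later work \cite{BFSS}. We know of no construction with $dH>1$ and $H\neq1/2$. The different problem of long times at a fixed interaction range is studied in \cite{CKMX}.

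In this paper we settle the existence problem for all $dH<2$ and all $g>0$: the measures $\mu_\varepsilon$ converge if and only if
\[
(d+2)H<3.
\]
The limit has a density proportional to $\exp(-gL_c)$ if $dH<3/2$, and it is singular if $dH\geq3/2$. The threshold can be seen in a simple computation. Adding a drift of velocity $y$ lowers $\E L_\varepsilon$, to second order in $y$, by about $|y|^2\int_0^Tu^2(\varepsilon+u^{2H})^{-d/2-1}du$, and this stays bounded exactly when $(d+2)H<3$. Our results cover every $H\in(0,1)$ for $d=2,3$. For $d\geq4$ they leave open the critical and supercritical values $2/d\leq H\leq1/2$.

Several tools come from earlier work. Differentiation with respect to a gap in the time variables is Bolthausen's \cite{B93}. In place of the Markov property we use a finite range decomposition in the spirit of \cite{BGM}, and the expansion in the proof of Theorem \ref{T1} is a multiscale variant of the lace expansion \cite{BS85}.

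Section 2 sets up the decomposition. In Section 3 we prove a locality estimate (Theorem \ref{T1}) and then the main results, existence (Theorem \ref{T2}) and non-existence (Theorem \ref{T3}). The Appendix contains the a priori bounds and does not depend on Section 3.

\section{Preliminaries}

Intervals are open, and partitions are understood up to endpoints. We write $|I|$ for the length of $I$, $D_I(t)$ for the distance from $t$ to $\partial I$, and $3I$, $5I$ for concentric dilates. We put $K:=(-1,T+1)$. The letters $C,c$ denote positive constants which may change from line to line.

\medskip\noindent
{\bf Decomposition of the path.} Fix an even $\psi\in C_c^\infty((-1,1))$ with $\int\psi=1$ and put $\psi_\rho:=\rho^{-1}\psi(\cdot/\rho)$. We call $e_{x,\rho}:=c_H\rho^H\psi_\rho(\cdot-x)$ the \emph{bump} with radius $\rho$ and \emph{base} $(x-\rho,x+\rho)$. Let $W$ be an $\R^d$-valued white noise on $\R\times(0,\infty)$. By scaling, for a suitable $c_H$ we may take
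\[
B_t=\int\big(e_{x,\rho}(t)-e_{x,\rho}(0)\big)\,W(dx,d\rho).
\]
Only increments will matter, so we identify paths which differ by a constant. For a bounded interval $I$ let $B^I_t$ be the integral of $e_{x,\rho}(t)$ against $W$ over the bumps with base in $I$, and let $B^\R:=B$. The process $B^I$ is continuous and vanishes outside $I$. Disjoint intervals give independent processes, and $B^I-B^J$ is independent of $B^J$ for $J\subset I$.

Shifting $W$ by $\xi\in L^2$ shifts $B$ by $k_\xi:=\int\xi(x,\rho)e_{x,\rho}\,dx\,d\rho$. For the derivatives of order $p=1,2$, Young's inequality and direct integration give
\begin{equation}\label{bumps}
\begin{split}
\Big\|\int\xi(x,\rho)e^{(p)}_{x,\rho}\,dx\Big\|_{L^2(\R)}&\leq C\rho^{H-p}\|\xi(\cdot,\rho)\|_{L^2},\\
\int_{\rho\geq\rho_0}|e_{x,\rho}^{(p)}(t)|^2\,dx\,d\rho&\leq C\rho_0^{2H-2p}.
\end{split}
\end{equation}

Let $\Sigma$ be the covariance matrix of one coordinate of the increments $B^I_{t_i}-B^I_{s_i}$, $1\leq i\leq m$. Suppose that, for each $i$, one of the points $s_i,t_i$ has distance at least $\rho_i$ from the other one, from $\partial I$, and from all $s_j,t_j$ with $j<i$. Then we have the local nondeterminism bound
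\begin{equation}\label{lnd}
\det\Sigma\geq c^m\prod_i\rho_i^{2H}.
\end{equation}
Indeed, the bumps based within distance $\rho_i$ of that point contribute $c\rho_i^{2H}$ to the variance of the $i$-th increment and do not enter the earlier ones. For two increments of $B$ we also recall that
\begin{equation}\label{two}
\E\,p_\varepsilon(B_{t_1}-B_{s_1})p_{\varepsilon'}(B_{t_2}-B_{s_2})=(2\pi)^{-d}\det\big(\Sigma+\mathrm{diag}(\varepsilon,\varepsilon')\big)^{-d/2}.
\end{equation}
In particular the two factors on the left have nonnegative covariance.

\medskip\noindent
{\bf Potentials.} Fix $G>0$. A \emph{potential} is a bounded measurable function $v(s,t,x)\geq0$ which is symmetric in $(s,t)$, even in $x\in\R^d$, zero unless $s,t\in[0,T]$, and satisfies $\int v(s,t,x)\,dx\leq G$. Constants may depend on $G$ but never on $v$; in particular they do not depend on $\sup v$. For a path $\omega$ put
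\[
V_v(A,A'):=\int_Ads\int_{A'}dt\,v(s,t,\omega_t-\omega_s),\qquad V_v(A):=\tfrac12V_v(A,A),
\]
and $V_v:=V_v(K)$. We omit the index $v$ when it is fixed. With $\omega=B$ let
\[
\mathcal Z(v):=\E e^{-V_v},\qquad\langle F\rangle_v:=\E(Fe^{-V_v})/\mathcal Z(v).
\]
The measure $\mu_\varepsilon$ corresponds to $v_\varepsilon:=gp_\varepsilon(x)1_{[0,T]^2}(s,t)$. Write $v^u:=v1_{\{|t-s|>u\}}$. Differentiating $\log\mathcal Z(v^u)$ in $u$ gives
\begin{equation}\label{gap}
\log\mathcal Z(v)=-\int_0^Tdu\int_0^{T-u}ds\,\big\langle v(s,s+u,B_{s+u}-B_s)\big\rangle_{v^u}.
\end{equation}

\medskip\noindent
{\bf Exponents and norms.} The multiscale estimates are proved under the assumption
\begin{equation}\label{A}
1\leq dH<2,\qquad(d+2)H<3.
\end{equation}
Put $\alpha:=2-dH$ and $\nu:=\min\{1,2-2H\}$. Then $\nu\geq\alpha$ and $\nu>dH-1$. Fix $\lambda$ with $\max\{0,2H-1\}<\lambda<\alpha$. Let $\tau>0$ be so small that
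\[
\gamma:=\alpha-3\tau>\max\{\lambda,5\tau\},\qquad\mbox{and put}\quad\kappa:=\nu-\tau.
\]
For a function $h$ which is locally $H^2$ define
\begin{gather*}
N_I(h):=\int_I\big(|h'|^2+D_I^2|h''|^2\big)D_I^{1+\lambda-2H}dt,\qquad\|h\|_I^2:=|I|^{-\lambda}N_I(h),\\
[h]_J^2:=|J|^{1-2H}\int_{3J}\big(|h'|^2+|J|^2|h''|^2\big)dt.
\end{gather*}
Since $1+\lambda-2H>0$, we have $\|h\|_J\leq[h]_J$, and $\sum_JN_J(h)\leq N_I(h)$ for disjoint intervals $J\subset I$. If $J$ and $I$ are concentric and $|J|\leq|I|/6$, the Sobolev bound for $h'$ on the middle half of $I$ gives
\begin{equation}\label{conc}
[h]_J^2\leq C(|J|/|I|)^{2-2H}\|h\|_I^2.
\end{equation}
Finally, for $I\subset K$ and $\|h\|_I<\infty$ put
\begin{gather*}
Z_I:=\E\big(e^{-V(I)}(B^I)\big),\qquad w_I:=e^{-V(I)}/Z_I,\\
z_I(h):=\E w_I(B^I+h),\qquad q_I(h):=|I|^\gamma(1+\|h\|_I^2).
\end{gather*}
We call $I$, with halves $I'$ and $I''$, \emph{regular} if
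\begin{equation}\label{reg}
|z_I(h)-1|\leq e^{q_I(h)}-1\ \mbox{ for all }h,\qquad Z_I\geq e^{-|I|^{\gamma/2}}Z_{I'}Z_{I''}.
\end{equation}
Lemma \ref{Lreg} in the Appendix shows that all intervals of length at most $\bar r$ are regular, where $\bar r$ does not depend on $v$ and may be taken as small as we wish. The small constant $c_0$ used below is fixed after Lemma \ref{Lgauss}.

\section{Theorems and Proofs}

\begin{theorem}\label{T1}
Assume \eqref{A} and let $\eta>0$. There is a constant $C$ with the following property. Let $0\leq s<t\leq T$, $u:=t-s$ and $3u\leq r\leq1$, and let $I$ be the interval of length $r$ concentric with $(s,t)$. Let $\varphi\geq0$ be bounded and even with $\int\varphi\leq G$. If two potentials $v,v'$ agree on $I\times I\times\R^d$, then
\[
\big|\langle\varphi(B_t-B_s)\rangle_v-\langle\varphi(B_t-B_s)\rangle_{v'}\big|\leq Cu^{-dH-\eta}r^\alpha(u/r)^\nu.
\]
\end{theorem}

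\noindent\textbf{Proof.} Take $\tau\leq\eta/8$ and put $f:=u^{dH}\varphi(\omega_t-\omega_s)$. By Lemma \ref{Lreg} (iii), $\langle f\rangle_v\leq C$, so we may assume $r_0:=3u\leq\bar r$. Define $r_{k+1}:=r_k^{1-\tau}$ as long as this is at most $\bar r$, and let $r_n$ be the last of these numbers. Then $n\leq C\log\log(1/u)$ and $r_n\geq\bar r^2$. For $0\leq k\leq n$ let $I_k$ be the interval of length $r_k$ concentric with $(s,t)$. Put $I_{n+1}:=K$, $r_{n+1}:=|K|$, $I_{-1}:=\emptyset$, $r_{-1}:=r_0$, and $A_k:=I_k\setminus I_{k-1}$. By \eqref{conc}, for small $\bar r$,
\begin{equation}\label{eighth}
\|h\|_{I_j}^2\leq[h]_{I_j}^2\leq\tfrac18\|h\|_{I_k}^2\qquad(0\leq j<k\leq n).
\end{equation}

Let $\bar f_k$ be the mean of $f$ for the potential $v1_{I_k\times I_k}$. Thus $\bar f_k\leq C$ and $\bar f_{n+1}=\langle f\rangle_v$. For $k\leq n$ set
\[
F_k:=(f-\bar f_k)w_{I_k},\qquad\Phi_k(h):=\E F_k(B^{I_k}+h).
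\]
By the definition of $\bar f_k$ and by Lemma \ref{Ldom},
\begin{equation}\label{basic}
\E\Phi_k(B-B^{I_k})=0,\qquad\E|F_k|(B^{I_k}+h)\leq Ce^{c_0\|h\|_{I_k}^2}.
\end{equation}
Let $\mathcal M_k$ be the smallest number $\geq1$ such that
\begin{align*}
|\Phi_j(h)|&\leq\mathcal M_k(r_0/r_j)^\kappa e^{c_0\|h\|_{I_j}^2}&&\mbox{for all $h$ and }0\leq j\leq\min\{k,n\},\\
|\bar f_j-\bar f_{j-1}|&\leq\mathcal M_k\,r_j^{\gamma-2\tau}(r_0/r_j)^\kappa&&\mbox{for }1\leq j\leq k.
\end{align*}
Then $\mathcal M_0\leq C$. Summing the second bound and using \eqref{reg}, we get for $0\leq j\leq k\leq n$
\begin{equation}\label{inner}
\big|\E\big((f-\bar f_k)w_{I_j}\big)(B^{I_j}+h)\big|\leq C\mathcal M_k(r_0/r_j)^\kappa e^{c_0\|h\|_{I_j}^2}.
\end{equation}
We write $\Xi$ for any factor of the form $\exp(C\sqrt{\log(1/u)})$; note that $C^{n+2}\leq\Xi$. We shall prove that $\mathcal M_{k+1}\leq\Xi\mathcal M_k$ for $0\leq k\leq n$.

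\medskip\noindent
{\bf Step 1: The expansion.} For $p>q\geq0$ and $O:=I_p\setminus I_q$, telescoping the factor $e^{-V(O,I_q)}$ gives
\[
e^{-V(I_p)}=e^{-V(O)}e^{-V(I_q)}\Big(1-\sum_{q'=-1}^{q-1}\big(1-e^{-V(O,A_{q'+1})}\big)e^{-V(O,I_q\setminus I_{q'+1})}\Big).
\]
In each term with $q'\geq0$ we apply this identity again to $e^{-V(I_q)}$, with $(q,q')$ in place of $(p,q)$. Iteration yields
\begin{equation}\label{lace}
e^{-V(I_{k+1})}=\sum(-1)^{m-1}e^{-V(I_{p_m})}\prod_{l=1}^me^{-V(O_l)}\prod_{l=1}^{m-1}\Gamma_l.
\end{equation}
The sum runs over the $2^{k+1}$ sequences $p_0=k+1>p_1=k>p_2>\dots>p_m\geq-1$ with $m\geq1$, and $O_l:=I_{p_{l-1}}\setminus I_{p_l}$. The factor $\Gamma_l$ depends only on the path on $O_l\cup O_{l+1}$, and
\[
0\leq\Gamma_l\leq V(O_l,A_{p_{l+1}+1}).
\]
In Steps 2 and 3 we assume $k<n$, take $\omega=B^{I_{k+1}}+h$, abbreviate $\|h\|:=\|h\|_{I_{k+1}}$, and insert \eqref{lace} into
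\[
\widetilde\Phi(h):=\E\big((f-\bar f_k)w_{I_{k+1}}\big)(\omega).
\]

\medskip\noindent
{\bf Step 2: Terms with $m\geq2$.} Let $\mathcal P$ be the family of components of $O_1,\dots,O_m$. Then $\sum_{J\in\mathcal P}|J|^\gamma\leq C$. Suppose first that $p_m\geq0$. By Lemma \ref{Lreg} (i),
\[
Z_{I_{k+1}}\geq2^{-m}Z_{I_{p_m}}\prod_{J\in\mathcal P}Z_J.
\]
We integrate out $B^{I_{p_m}}$, which enters only $(f-\bar f_k)w_{I_{p_m}}$, and use \eqref{inner}. Next we bound each $\Gamma_l$ as above and drop the interaction between the two components of each $O_l$. Lemma \ref{Ldom} with $J_*=I_{p_m}$, together with \eqref{eighth}, bounds the term by
\begin{equation}\label{term}
C^m\mathcal M_k(r_0/r_{p_m})^\kappa e^{c_0\|h\|^2}\int\det\Sigma^{-d/2}\prod_{l=1}^{m-1}ds_l\,dt_l.
\end{equation}
Here $s_l\in O_l$, $t_l\in A_{p_{l+1}+1}\subset O_{l+1}$, and $\Sigma$ belongs to the increments over the pairs $(s_l,t_l)$.

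Apply \eqref{lnd} twice: with the points $t_l$ in order of increasing $l$, and with the points $s_l$ in order of decreasing $l$. The geometric mean of the two bounds is
\begin{equation}\label{det}
\det\Sigma^{-d/2}\leq C^m\prod_{l=1}^{m-1}D_{O_l}(s_l)^{-dH/2}D_{I_{p_l}}(t_l)^{-dH/2}.
\end{equation}
Since $dH/2<1$ and $r_{p+1}\leq r_p^{1-\tau}$, the integral of the $l$-th factor is at most
\[
Cr_{p_{l-1}}^{\alpha/2}\,r_{p_l}^{\alpha/2}\,\frac{r_{p_{l+1}+1}}{r_{p_l}}\leq Cr_{p_{l-1}}^{\alpha-\tau}\Big(\frac{r_{p_{l+1}}}{r_{p_l}}\Big)^{1-\tau}.
\]
The ratios telescope, so the integral in \eqref{term} is at most $C^mr_{k+1}^\gamma(r_{p_m}/r_k)^{1-\tau}$.

If $p_m=-1$, there is no innermost interval to integrate out and we use $|f-\bar f_k|\leq f+C$. The summand $C$ is treated as before. For the summand $f$ we add the pair $(s,t)$ to the list, last in the first ordering and first in the second. Among the other points only $t_{m-1}$ can lie in $I_0$. Hence one of $s,t$ has distance at least $u/2$ from all of them. So \eqref{det} acquires a factor $Cu^{-dH}$, which cancels the factor $u^{dH}$ in $f$, and the same bound results.

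As $\kappa\leq1-\tau$, all terms with $m\geq2$ together are bounded by
\begin{equation}\label{err}
\Xi\mathcal M_k\,r_{k+1}^\gamma(r_0/r_k)^\kappa e^{c_0\|h\|^2}.
\end{equation}

\medskip\noindent
{\bf Step 3: The term with $m=1$.} Let $A^\pm$ be the components of $A_{k+1}$, and let $\Theta:=Z_{I_{k+1}}/(Z_{I_k}Z_{A^-}Z_{A^+})\in[1/2,2]$. The term equals
\[
\Theta^{-1}\E\big(\Phi_k(\omega-B^{I_k})\,w_{A^-}w_{A^+}e^{-V(A^-,A^+)}\big).
\]
By Lemma \ref{Ldom} and \eqref{lnd}, replacing the last factor by $1$ produces an error bounded by \eqref{err}. We then integrate out $B^{A^\pm}$, which turns $w_{A^\pm}$ into $z_{A^\pm}(\omega-B^{A^\pm})$. By \eqref{reg}, for small $\bar r$, the product of these two factors differs from $1$ by at most
\[
Cr_{k+1}^\gamma\exp\Big(\frac{c_0}{32}\sum_\pm\|\omega-B^{A^\pm}\|_{A^\pm}^2\Big).
\]
Use $\sum_\pm\|h\|_{A^\pm}^2\leq4\|h\|^2$, \eqref{eighth}, \eqref{expm} and H\"older's inequality. They show that replacing the product by $1$ again produces an error bounded by \eqref{err}.

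Since $r_k/r_{k+1}=r_k^\tau\geq r_{k+1}^{2\tau}$, we have shown
\begin{equation}\label{step}
|\widetilde\Phi(h)-\Theta^{-1}P(h)|\leq\Xi\mathcal M_k\,r_{k+1}^{\gamma-2\tau}(r_0/r_{k+1})^\kappa e^{c_0\|h\|^2},
\end{equation}
where $P(h):=\E\Phi_k(h+B^{I_{k+1}}-B^{I_k})$. Average \eqref{step} over $h=B-B^{I_{k+1}}$. The mean of $P$ is zero by \eqref{basic}. The mean of $\widetilde\Phi$ is $\bar f_{k+1}-\bar f_k$ times the mean of $z_{I_{k+1}}$, which is at least $1/2$ by \eqref{reg} and \eqref{expm}. Therefore
\begin{equation}\label{means}
|\bar f_{k+1}-\bar f_k|\leq\Xi\mathcal M_k\,r_{k+1}^{\gamma-2\tau}(r_0/r_{k+1})^\kappa.
\end{equation}

Now apply Lemma \ref{Lsmooth} (ii) to $F_k$ with $a=\mathcal M_k(r_0/r_k)^\kappa\geq u$. With \eqref{conc}, \eqref{eighth} and $\kappa\leq2-2H$ it gives
\[
|P(h)-P(0)|\leq\Xi\mathcal M_k(r_0/r_{k+1})^\kappa e^{c_0\|h\|^2}.
\]
Averaging over $h$ as before shows that $|P(0)|\leq\Xi\mathcal M_k(r_0/r_{k+1})^\kappa$. Finally, $\Phi_{k+1}=\widetilde\Phi-(\bar f_{k+1}-\bar f_k)z_{I_{k+1}}$. These bounds, \eqref{step} and \eqref{means} give $\mathcal M_{k+1}\leq\Xi\mathcal M_k$.

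\medskip\noindent
{\bf Step 4: The last scale.} For $k=n$ we take $\omega=B$ and insert \eqref{lace} into
\[
\bar f_{n+1}-\bar f_n=\E\big((f-\bar f_n)e^{-V(K)}\big)/\mathcal Z(v).
\]
Cut $O_1=K\setminus I_n$ into as few intervals of length at most $\bar r$ as possible, drop the interactions between them, and bound $\mathcal Z(v)$ from below by Lemma \ref{Lreg} (ii). The argument of Step 2 then bounds each term, including the one with $m=1$, by $C^m\mathcal M_n(r_0/r_n)^\kappa$. Since $r_n\geq\bar r^2$, this proves \eqref{means} for $k=n$.

Consequently $\mathcal M_{n+1}\leq\Xi^{n+2}\leq Cu^{-\tau}$. Let $k\leq n$ be the largest index with $r_k\leq r$. Then $r_j\geq r$ for $j>k$, and $\gamma-2\tau<\kappa$, so
\[
|\langle f\rangle_v-\bar f_k|\leq C(n+1)u^{-\tau}r^{\gamma-2\tau}(u/r)^\kappa\leq Cu^{-8\tau}r^\alpha(u/r)^\nu.
\]
As $I_k\subset I$, the number $\bar f_k$ is the same for $v$ and $v'$. \qed

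\begin{theorem}\label{T2}
Assume that $d\geq2$, $dH<2$ and $(d+2)H<3$. Let $g,T>0$.\newline
(i) As $\varepsilon\searrow0$, $\mu_\varepsilon$ converges weakly on $C([0,T];\R^d)$ to a probability measure $\mu$.\newline
(ii) If $dH<3/2$, then $\exp(-gL_{\varepsilon,c})\to\exp(-gL_c)$ in $L^p$ for every $p<\infty$, and $d\mu=e^{-gL_c}d\P/\E e^{-gL_c}$.\newline
(iii) If $dH\geq3/2$, then $\mu$ and $\P$ are mutually singular.
\end{theorem}

For $d\geq2$ the condition $dH<3/2$ implies $(d+2)H<3$. Thus $\exp(-gL_c)$ is integrable for all $g>0$ whenever $L_c$ exists.

\medskip
\noindent\textbf{Proof.} For $dH<1$ the assertions follow from the $L^2$-convergence of $L_\varepsilon\geq0$, as observed in \cite{GOSS}. We therefore assume \eqref{A}.

\medskip\noindent
(i) By Lemma \ref{Lreg} (iii), $\langle|B_t-B_s|^p\rangle_{v_\varepsilon}\leq C_p|t-s|^{pH}$ for all $p\geq1$. So the family $(\mu_\varepsilon)$ is tight.

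Let $\tilde v$ be a potential which vanishes for $|t-s|\leq a$, where $0<a\leq1$, and put $F:=\exp(-V_{\tilde v})$. Then $\langle F\rangle_v=\mathcal Z(v+\tilde v)/\mathcal Z(v)$. Let $b\leq a/3$. By \eqref{gap}, and by Theorem \ref{T1} with $r=a$ applied to $v_\varepsilon^u$ and $(v_\varepsilon+\tilde v)^u$,
\begin{equation}\label{cauchy}
\big|\langle F\rangle_{v_\varepsilon}-\langle F\rangle_{v_\varepsilon^b}\big|\leq\big|\log\langle F\rangle_{v_\varepsilon}-\log\langle F\rangle_{v_\varepsilon^b}\big|\leq C_a\int_0^bu^{\nu-dH-\eta}du.
\end{equation}
Since $\nu>dH-1$, for small $\eta$ the right side tends to zero with $b$, uniformly in $\varepsilon$. For fixed $b$, Lemma \ref{Lgap} shows that $V_{v^b_\varepsilon}$ converges in $L^2$, so $\langle F\rangle_{v_\varepsilon^b}$ converges as $\varepsilon\searrow0$. Hence $\langle F\rangle_{v_\varepsilon}$ converges.

Let $a$ and $G$ vary, and let $\tilde v$ be continuous on $[0,T]^2\times\R^d$. The resulting functionals $F$ are bounded and continuous and form a class closed under products. Their values determine each increment $\omega_t-\omega_s$ up to sign. They thus determine the products $\omega_t\otimes\omega_s+\omega_s\otimes\omega_t$, and hence a path with $\omega_0=0$ up to one global sign. All limit points of $(\mu_\varepsilon)$ are invariant under $\omega\mapsto-\omega$, so they coincide.

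\medskip\noindent
(ii) Write $v=v_\varepsilon$ and $f:=gp_\varepsilon(B_{s+u}-B_s)$. By \eqref{gap},
\[
\log\E e^{-gL_{\varepsilon,c}}=\int_0^Tdu\int_0^{T-u}ds\,\big(\E f-\langle f\rangle_{v^u}\big).
\]
For small $u$, apply Theorem \ref{T1} with $r=3u$ to $v^u$ and $v^u1_{I\times I}$, and then Lemma \ref{Lgap}. This bounds the integrand by $Cu^{2-2dH-\eta}$. For the other $u$ it is bounded by Lemma \ref{Lreg} (iii). Since $dH<3/2$, we obtain $\sup_\varepsilon\E e^{-gL_{\varepsilon,c}}<\infty$ for every $g>0$. Together with the convergence $L_{\varepsilon,c}\to L_c$ in $L^2$ from \cite{HN05}, this proves (ii).

\medskip\noindent
(iii) Keep the notation $v$ and $f$. Now $\nu>dH-1\geq\alpha$. Take $r=u^{1-\alpha/8}$ in Theorem \ref{T1} and Lemma \ref{Lgap}, and let $I$ be the corresponding interval. For every potential $\hat v$ we get, with some $\sigma>0$,
\begin{equation}\label{second}
\langle f\rangle_{\hat v^u}=\E f-\Cov\big(f,V_{\hat v^u}(I)\big)+O(u^{2-2dH+\sigma}).
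\end{equation}
Let $a$ be small, $\varepsilon\leq a^{2H}$, $v_1:=v-\frac12v^a$ and $F_\varepsilon:=\exp(-\frac12V_{v^a})$. By \eqref{gap},
\begin{multline}\label{hell}
\log\big(\langle1/F_\varepsilon\rangle_v\,\E F_\varepsilon\big)=\log\frac{\mathcal Z(v_1)\mathcal Z(v^a/2)}{\mathcal Z(v)}\\
=\iint_{u>a}\big(\langle f\rangle_{v^u}-\langle f\rangle_{v^u/2}\big)\,ds\,du+\iint_{u<a}\big(\langle f\rangle_{v^u}-\langle f\rangle_{v_1^u}\big)\,ds\,du.
\end{multline}
Put $R(a):=\int_a^1u^{2-2dH}du$. Then $R(a)\to\infty$ as $a\to0$, and $R(a)\geq ca^{3-2dH}$. Fix a small $\theta>0$.

For $u\geq a^{1+\theta}$ we use \eqref{second}. If $\theta$ is small, the errors integrate to $o(R(a))$. By \eqref{two} the covariance terms contribute a nonpositive amount to both integrals in \eqref{hell}. Moreover, let $u>a$ be small and $s\in[T/4,T/2]$. For $s'\in[s-cu,s]$ and $t'\in[s+u,s+u+cu]$, the increments over $(s,s+u)$ and $(s',t')$ have correlation at least $1/2$. Hence \eqref{two} gives $\Cov(f,V_{v^u}(I))\geq cu^{2-2dH}$. So the range $u\geq a^{1+\theta}$ contributes at most $-cR(a)$.

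For $u<a^{1+\theta}$ we use Theorem \ref{T1} with $r=a$. This range contributes at most
\[
Ca^{3-2dH}a^{\theta(\nu+1-dH)-(1+\theta)\eta}=o(R(a)),
\]
provided $\eta$ is small. We conclude that
\[
\langle1/F_\varepsilon\rangle_{v_\varepsilon}\,\E F_\varepsilon\leq\Omega^2\qquad(\varepsilon\leq a^{2H}),\qquad\mbox{where }\Omega:=e^{-cR(a)}.
\]

Fix $a$, and let $m:=\lim_\varepsilon\E F_\varepsilon>0$ and $\chi(y):=m/(m+\Omega y)$. From $\chi(y)\leq m/(\Omega y)$ and $1-\chi(y)\leq\Omega y/m$ we get
\[
\limsup_{\varepsilon\searrow0}\langle\chi(F_\varepsilon)\rangle_{v_\varepsilon}\leq\Omega,\qquad\limsup_{\varepsilon\searrow0}\E(1-\chi(F_\varepsilon))\leq\Omega.
\]
Apply \eqref{cauchy} to $F_\varepsilon^2$, $F_\varepsilon F_{\varepsilon'}$ and $F_{\varepsilon'}^2$. By Jensen's inequality $\mathcal Z(v_\varepsilon^b)\geq1/C_b$, so
\[
\langle(F_\varepsilon-F_{\varepsilon'})^2\rangle_{v_\varepsilon}\leq C_ab^{\nu+1-dH-\eta}+C_b\,\E(F_\varepsilon-F_{\varepsilon'})^2.
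\]
By Lemma \ref{Lgap} the left side therefore tends to zero as $\varepsilon,\varepsilon'\searrow0$. The function $\chi$ is Lipschitz on $[0,1]$, and $\chi(F_{\varepsilon'})$ is a continuous functional of the path with values in $[0,1]$. For small $\varepsilon'$ its integral is thus at most $2\Omega$ under $\mu$ and at least $1-2\Omega$ under $\P$. Letting $a\to0$ proves (iii). \qed

\begin{theorem}\label{T3}
Assume that $d\geq2$, $H>1/2$ and $(d+2)H\geq3$. Then for all $g,T,R>0$,
\[
\lim_{\varepsilon\searrow0}\mu_\varepsilon\Big(\sup_{t\leq T}|B_t|\leq R\Big)=0.
\]
In particular, $\mu_\varepsilon$ has no weak limit point as $\varepsilon\searrow0$ if $dH<2$ and $(d+2)H\geq3$.
\end{theorem}

\noindent\textbf{Proof.} The last sentence follows from the first, since its hypotheses imply $H>1/2$. Put
\[
\theta:=\varepsilon^{(d+2)/6},\qquad\Lambda:=\varepsilon/\theta^2=\theta\varepsilon^{-d/2}\to\infty.
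\]
The ratio $\theta^{2H}/\varepsilon$ equals $\sigma:=1$ if $(d+2)H=3$, and decreases to $\sigma:=0$ otherwise. For a unit vector $\mathbf e$ and $x\geq0$ let
\[
m(x):=\int_0^\infty p_{1+\sigma y^{2H}}(xy\mathbf e)\,dy.
\]

\medskip\noindent
{\bf Lower bound.} Let $x>0$. By Lemma \ref{Lsmooth} (i), on $[0,T]$ the drift $h(t)=x\sqrt\Lambda\,t\mathbf e$ is a shift $k_\xi$ with $\|\xi\|^2\leq2C_0x^2\Lambda$, for a constant $C_0$. The Cameron--Martin formula and Jensen's inequality give
\[
\log\E e^{-gL_\varepsilon}\geq-C_0x^2\Lambda-gT\int_0^\infty p_{\varepsilon+u^{2H}}(h(u))\,du.
\]
Substituting $u=\theta y$ and using dominated convergence, we find
\[
\liminf_{\varepsilon\searrow0}\Lambda^{-1}\log\E e^{-gL_\varepsilon}\geq-C_0x^2-gTm(x).
\]
For a suitable $x$ the right side is strictly larger than $-gTm(0)$. If $\sigma=0$, this holds because $m(0)=\infty$. If $\sigma=1$, then $m(0)<\infty$ and $\int_0^\infty y^2(1+y^{2H})^{-d/2-1}dy=\infty$. So Fatou's lemma gives $(m(0)-m(x))/x^2\to\infty$ as $x\to0$.

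\medskip\noindent
{\bf Upper bound.} For $A>0$ put
\[
S(\omega):=\int_0^Ady\int_0^{T-A\theta}ds\,p_1\big(\varepsilon^{-1/2}(\omega_{s+y\theta}-\omega_s)\big).
\]
Then $L_\varepsilon\geq\Lambda S(B)$ and $\E S(B)\to Tm_A$, where $m_A:=\int_0^Ap_{1+\sigma y^{2H}}(0)\,dy$. Moreover,
\begin{equation}\label{lip}
|S(\omega+k)-S(\omega)|\leq C_A\Lambda^{-1/2}\|k'\|_{L^1(0,T)}.
\end{equation}
Let $\Pi$ be linear interpolation on the grid of mesh $T/N$. We claim that
\[
\delta_N:=\sup_{\|\xi\|\leq1}\|(k_\xi-\Pi k_\xi)'\|_{L^1(0,T)}\to0\qquad(N\to\infty).
\]
Indeed, by \eqref{bumps} the bumps of radius below $\rho_0$ contribute at most $C\rho_0^{H-1/2}$, and the others at most $C\rho_0^{H-2}/N$. Gaussian concentration and \eqref{lip} now give, for $\eta>0$,
\[
\P\big(S(B-\Pi B)\leq\E S(B-\Pi B)-\eta\big)\leq\exp\big(-\eta^2\Lambda/(2C_A^2\delta_N^2)\big).
\]
We have $\|(\Pi B)'\|_{L^1}\leq2N\sup|B|$. So for fixed $N$, by \eqref{lip}, $S(B)-S(B-\Pi B)$ tends to zero in mean, and uniformly on $\{\sup|B|\leq R\}$. Taking $N$ large and then $\eta$ small, we obtain
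\[
\limsup_{\varepsilon\searrow0}\Lambda^{-1}\log\E\big(e^{-gL_\varepsilon};\,\sup|B|\leq R\big)\leq-gTm_A.
\]
Let $A\to\infty$, so that $m_A\to m(0)$, and compare with the lower bound. \qed

\section*{Appendix}

We assume \eqref{A} throughout, except in Lemma \ref{Lsmooth} (i), which holds for all $H$. A nonnegative quadratic form $Q$ of $W$ has trace $\E Q$, and its operator norm is at most its trace. Diagonalization shows that
\begin{equation}\label{quad}
\E e^Q\leq e^{2\E Q}\qquad\mbox{if the operator norm of $Q$ is at most }1/4.
\end{equation}

\begin{lemma}\label{Lgauss}
Let $\mathcal P$ be a finite family of disjoint intervals in $K$. Let $X$ be the part of $B$ generated by a set of bumps, none of which has its base inside a member of $\mathcal P$. Then $\E\|X\|_J^2\leq C$ for $J\in\mathcal P$, and $\sum_{J\in\mathcal P}N_J(X)$ has operator norm at most $C$. The constant does not depend on $\mathcal P$ or on the set of bumps.
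\end{lemma}

\noindent\textbf{Proof.} A bump of radius $\rho$ which contributes at $t\in J$ satisfies $D_J(t)\leq2\rho$. By \eqref{bumps}, $\E|X^{(p)}(t)|^2\leq CD_J(t)^{2H-2p}$ for $p=1,2$. Hence $\E N_J(X)\leq C\int_JD_J^{\lambda-1}\leq C|J|^\lambda$.

Let $\xi$ be carried by the given set of bumps. For the same reason, the bumps of a fixed radius $\rho\leq1$ contribute at most $C\rho^{(\lambda-1)/2}\|\xi(\cdot,\rho)\|_{L^2}$ to the seminorm $(\sum_JN_J(k_\xi))^{1/2}$. The integral of this over $\rho\leq1$ is at most $C\|\xi\|$. The bumps with $\rho>1$ produce a function whose first two derivatives are bounded by $C\|\xi\|$. \qed

We fix $c_0>0$ such that $c_0\E\|X\|_J^2\leq1/100$ in the situation of Lemma \ref{Lgauss}. By \eqref{quad},
\begin{equation}\label{expm}
\E\exp(16c_0\|X\|_J^2)\leq2.
\end{equation}

\begin{lemma}\label{Lsmooth}
(i) For $k\in H^2(3J)$ there is a $\xi$, carried by bumps with base in $5J$, such that $\|\xi\|\leq C[k]_J$ and $k_\xi-k$ is constant on $J$.\newline
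(ii) Let $5J\subset I\subset K$. Let $F$ be a bounded even functional of the increments on $J$, and put $\Phi(h):=\E F(B^J+h)$. Suppose that, for some $A,a>0$ and all $h$,
\[
\E|F|(B^J+h)\leq Ae^{c_0\|h\|_J^2},\qquad|\Phi(h)|\leq aAe^{c_0\|h\|_J^2}.
\]
Then $P(h):=\E\Phi(h+B^I-B^J)$ satisfies
\[
|P(h)-P(0)|\leq CAa\,e^{C\sqrt{\log^+(1/a)}}\,[h]_J^2\,e^{2c_0[h]_J^2}.
\]
\end{lemma}

\noindent\textbf{Proof.} (i) By scaling we may take $|J|=1$. Subtract a constant from $k$ and multiply by a cutoff. This gives $\tilde k$, supported in $3J$, with $\|\tilde k\|_{H^2}\leq C[k]_J$ and $\tilde k-k$ constant on $J$. Let $\zeta$ be smooth, equal to $1$ near $0$ and to $0$ on $[1/2,\infty)$. Integrating $\partial_\rho(\zeta(\rho)\psi_\rho*\psi_\rho*\tilde k)$ gives Calder\'on's formula
\[
\tilde k=\int_0^{1/2}\psi_\rho*b_\rho\,d\rho,\qquad b_\rho:=-\big(\zeta'(\rho)\psi_\rho+2\zeta(\rho)\partial_\rho\psi_\rho\big)*\tilde k.
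\]
The moments of order $0$ and $1$ of $\partial_\rho\psi_\rho$ vanish, so $\|b_\rho\|_{L^2}\leq C\rho[k]_J$. Take $\xi(x,\rho):=c_H^{-1}\rho^{-H}b_\rho(x)$.

(ii) We may assume $a\leq1$ and $[h]_J>0$. Apply (i) to $k:=h/[h]_J$ and put
\[
\Psi(z):=\E\big(F(B^I)\exp(zW(\xi)-z^2\|\xi\|^2/2)\big),\qquad z\in\mathbb C.
\]
This function is entire and even, and $\Psi(x)=P(xk)$ for real $x$. By the Cameron--Martin formula, $\|k\|_J\leq1$ and \eqref{expm},
\[
|\Psi(x)|\leq2aAe^{2c_0x^2},\qquad|\Psi(x+iy)|\leq2Ae^{2c_0x^2+Cy^2}.
\]
The first bound proves the claim when $[h]_J\geq1$. Apply the three lines theorem to $\Psi(z)e^{-2c_0z^2}$ on the strips $0\leq\pm\mathrm{Im}\,z\leq1+\sqrt{\log(1/a)}$. It gives $|\Psi|\leq CAa\,e^{C\sqrt{\log(1/a)}}$ on the unit disc. Since $\Psi-\Psi(0)$ vanishes to second order at $0$, the Schwarz lemma proves the claim when $[h]_J\leq1$. \qed

\begin{lemma}\label{Ldom}
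Let $\omega=B^I+h$, where either $I\subset K$, or $I=\R$ and $h=0$. Let $\mathcal P$ be a finite family of disjoint intervals in $I\cap K$, of length at most $\ell\leq\bar r$, all of whose subintervals are regular. Let $Y=(\omega_{t_i}-\omega_{s_i})_{i\leq m}$, $m\geq0$, with points in $I$ and nondegenerate $\Sigma$. Let $J_*\subset I\cap K$ be an interval which meets neither these points nor the members of $\mathcal P$. If $\bar r$ is small, then for all $\varphi\geq0$,
\begin{multline*}
\E\Big(\varphi(Y)\,e^{c_0\|\omega-B^{J_*}\|_{J_*}^2}\prod_{J\in\mathcal P}w_J(\omega)\Big)\\
\leq C^{m+1}\exp\Big(C\sum_{J\in\mathcal P}|J|^\gamma+2\ell^{\gamma-\lambda}N_I(h)+2c_0\|h\|_{J_*}^2\Big)\E\varphi(\widetilde Y).
\end{multline*}
Here $\widetilde Y$ is Gaussian with the mean of $Y$ and twice its covariance, so that $\E\varphi(\widetilde Y)\leq\det\Sigma^{-d/2}\int\varphi$. The constant does not depend on $\bar r$. The bound also holds with all terms involving $J_*$ omitted.
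\end{lemma}

\noindent\textbf{Proof.} Halve every member of $\mathcal P$ which contains one of the $2m$ points, and repeat this $N$ times. By \eqref{reg} and positivity of $v$, each cut satisfies $w_J\leq e^{|J|^{\gamma/2}}w_{J'}w_{J''}$. In generation $j$ at most $2m$ intervals are cut, each of length at most $2^{-j}$. The intervals which still contain a point at the end have total weight at most $\exp(2m4^{-N}\sup v)$, and this is at most $2$ for large $N$. Hence
\[
\prod_{\mathcal P}w_J\leq C^{m+1}\prod_{\mathcal P'}w_J,\qquad\sum_{\mathcal P'}|J|^\gamma\leq\sum_{\mathcal P}|J|^\gamma+Cm,
\]
where $\mathcal P'$ consists of the intervals which contain no point.

Put $X:=B^I-B^{J_*}-\sum_{\mathcal P'}B^J$. The vector $Y$ depends only on $X$. Integrating out the $B^J$, $J\in\mathcal P'$, replaces $w_J$ by $z_J(h+X)\leq e^{q_J(h+X)}$. After separating $h$ from $X$, it remains to bound $\E(\varphi(Y)e^Q)$ for
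\[
Q:=2\sum_{\mathcal P'}|J|^{\gamma-\lambda}N_J(X)+2c_0\|X\|_{J_*}^2.
\]
By Lemma \ref{Lgauss}, $Q$ has trace at most $1+C\sum_{\mathcal P'}|J|^\gamma$, and operator norm at most $C\bar r^{\gamma-\lambda}+1/50\leq1/8$. Given $Y-\E Y=y$, the noise is the sum of a projected white noise and a deterministic vector of squared norm $\langle y,\Sigma^{-1}y\rangle$. Therefore \eqref{quad} gives
\[
\E(e^Q\mid Y-\E Y=y)\leq\exp\big(4\E Q+\tfrac14\langle y,\Sigma^{-1}y\rangle\big).
\]
Multiplying by the density of $Y$ proves the claim. \qed

\begin{lemma}\label{Lreg}
For every sufficiently small $\bar r$ and every potential $v$ the following hold.\newline
(i) Every interval $I\subset K$ with $|I|\leq\bar r$ is regular. For each partition of $I$ into three intervals, $1/2\leq Z_I/(Z_{J_1}Z_{J_2}Z_{J_3})\leq2$.\newline
(ii) $\mathcal Z(v)\geq c\prod_JZ_J$ for every partition of $K$ into at most $(T+5)/\bar r$ intervals of length at most $\bar r$.\newline
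(iii) $\langle\varphi(B_t-B_s)\rangle_v\leq C\,\E\varphi(\sqrt2(B_t-B_s))$ for $\varphi\geq0$ and $0\leq s<t\leq T$.\newline
The constants in (ii) and (iii) depend on $\bar r$.
\end{lemma}

\noindent\textbf{Proof.} (i) Let $I$ be partitioned into $M$ intervals $J$ of length at most $\ell\leq\bar r$, all of whose subintervals are regular, and suppose that $M\ell^\gamma\leq1$. Put
\[
X:=B^I-\sum_JB^J,\qquad\Theta(h):=z_I(h)Z_I\Big/\prod_JZ_J.
\]
For $s\in J$ and $t\in J'\neq J$, \eqref{lnd} gives $\Sigma\geq c(D_J(s)D_{J'}(t))^H$, and
\[
\int_J\int_{J'}(D_J(s)D_{J'}(t))^{-dH/2}\,dt\,ds\leq C\ell^\alpha.
\]
Apply $1-e^{-x}\leq x$ to the interaction between different $J$. Lemma \ref{Ldom} yields
\begin{equation}\label{cut1}
\Big|\Theta(h)-\E\prod_Jz_J(h+X)\Big|\leq CM^2\ell^\alpha\exp\big(2\ell^{\gamma-\lambda}N_I(h)\big).
\end{equation}
With $S:=\sum_Jq_J(h+X)$, \eqref{reg}, Lemma \ref{Lgauss} and \eqref{quad} give
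\begin{equation}\label{cut2}
\Big|\E\prod_Jz_J(h+X)-1\Big|\leq\E e^S-1\leq\exp\big(CM\ell^\gamma+2\ell^{\gamma-\lambda}N_I(h)\big)-1.
\end{equation}
In particular $|\Theta(0)-1|\leq C\ell^\gamma$ for $M\leq3$. Thus the second claim of (i) will follow from the first.

If $|I|^2\sup v\leq|I|^\gamma$, then $0\leq V(I)\leq|I|^\gamma$ and $I$ is regular. By induction it therefore suffices to prove that $I$, of length $r\leq\bar r$, is regular when all intervals of length at most $r/2$ are. The second condition in \eqref{reg} follows from the case $M=2$ above.

For the first condition, cut $I$ into $M:=\lceil r^{-\tau}\rceil$ equal parts of length $\ell=r/M$. Put $\delta:=\ell^\gamma$ and $y:=\|h\|_I^2$, so that $\ell^{\gamma-\lambda}N_I(h)=\delta M^\lambda y$. Below, $o(\cdot)$ refers to $r\to0$ and is uniform in $v$ and $h$. By the choice of the exponents,
\begin{equation}\label{small}
M^2\ell^\alpha+\delta^2M^4+\delta M^\lambda e^{C\sqrt{\log(1/\delta)}}=o(r^\gamma).
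\end{equation}

\medskip\noindent
{\bf Case $y\geq M$:} Here $M\delta\leq\delta y=o(r^\gamma)y$. By \eqref{cut1}--\eqref{small}, both $|\Theta(h)-1|$ and $|\Theta(0)^{-1}-1|$ are at most $e^{q_I(h)/2}-1$ for small $r$. The claim follows since $z_I(h)=\Theta(h)/\Theta(0)$.

\medskip\noindent
{\bf Case $y<M$:} By \eqref{reg},
\[
\Big|\prod_Jz_J(h+X)-1-\sum_J\big(z_J(h+X)-1\big)\Big|\leq e^S-1-S\leq S^2e^S.
\]
We have $S\leq3\delta M^2+2\delta\sum_J\|X\|_J^2$. By \eqref{expm} and convexity, $M^{-1}\sum_J\|X\|_J^2$ has a bounded exponential moment. Hence $\E S^2e^S\leq C\delta^2M^4$. With $P_J(h):=\E z_J(h+X)$ we obtain
\[
\Theta(h)-\Theta(0)=\sum_J\big(P_J(h)-P_J(0)\big)+o(r^\gamma).
\]
For every $J$, \eqref{reg} and \eqref{expm} give
\begin{equation}\label{crude}
|P_J(h)-P_J(0)|\leq C\delta(1+\|h\|_J^2).
\end{equation}
So the first two and the last two intervals contribute at most $C\delta M^\lambda(1+y)$. Each of the others satisfies $5J\subset I$ and
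\[
|P_J(h)-P_J(0)|\leq C\delta\,e^{C\sqrt{\log(1/\delta)}}[h]_J^2.
\]
This follows from \eqref{crude} if $[h]_J>1$, and from Lemma \ref{Lsmooth} (ii) with $F=w_J-1$ if $[h]_J\leq1$. For these intervals $D_I\geq\ell$ on $3J$, whence
\[
\sum_J[h]_J^2\leq3\ell^{-\lambda}N_I(h)=3M^\lambda y.
\]
By \eqref{small}, $|\Theta(h)-\Theta(0)|=o(r^\gamma)(1+y)$. Since $\Theta(0)\geq1/2$, we get $|z_I(h)-1|\leq q_I(h)$ for small $r$. This proves (i).

\medskip\noindent
(ii) Put $X:=B-\sum_JB^J$. By \eqref{expm} and a union bound, for small $\bar r$ the event that $q_J(X)\leq1/3$ for all $J$ has probability at least $1/2$. On this event $z_J(X)\geq1/2$. Hence
\[
\widehat Z:=\E\prod_Jw_J(B)=\E\prod_Jz_J(X)\geq c.
\]
Let $V_\times$ be the interaction between different $J$. As for \eqref{cut1}, $\E(V_\times\prod_Jw_J)\leq C$. Jensen's inequality gives $\mathcal Z(v)/\prod_JZ_J\geq\widehat Z\exp(-C/\widehat Z)\geq c$.

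\medskip\noindent
(iii) Drop $V_\times$ in the numerator, and apply (ii) and Lemma \ref{Ldom}. \qed

\begin{lemma}\label{Lgap}
Let $f=\varphi(B_{s+u}-B_s)$ with $\varphi\geq0$ and $\int\varphi\leq G$. Let $I$ be an interval of length $r\geq u$, and put $V:=V_{v^u}(I)$ and $\Delta:=r^2u^{-dH}$. Then $|\Cov(f,V)|\leq Cu^{-dH}\Delta$ and, if $\Delta$ is small enough,
\[
\frac{\E(fe^{-V})}{\E e^{-V}}=\E f-\Cov(f,V)+O(u^{-dH}\Delta^2).
\]
Moreover, for fixed $u>0$, $V_{v_\varepsilon^u}$ converges in $L^2$ as $\varepsilon\searrow0$.
\end{lemma}

\noindent\textbf{Proof.} Cut $I$ into at most $4r/u$ intervals of length at most $u/3$. Only pairs $J,J'$ at distance at least $u/3$ contribute to $V$. For $s_1,s_2\in J$ and $t_1,t_2\in J'$, apply \eqref{lnd} with the pair $(s,s+u)$ first, followed by $(s_1,t_1)$ and $(s_2,t_2)$. We may take for $\rho_i$ the minimum of $u/3$ and the distance from $s_i$ to $\{s,s+u\}\cup\{s_j:j<i\}$. We may equally use the corresponding quantity for $t_i$. The geometric mean of the two bounds has only singularities of order $dH/2<1$. Integrating it gives
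\[
\E\big(fV_{v^u}(J,J')^2\big)\leq Cu^{-dH}u^{2\alpha},
\]
and in the same way $\E V_{v^u}(J,J')^2\leq Cu^{2\alpha}$. By Minkowski's inequality,
\[
\E V^2+u^{dH}\E(fV^2)\leq C\Delta^2.
\]
The first two claims follow from this, from $\E f\leq Cu^{-dH}$ and from $|e^{-V}-1+V|\leq V^2$. Finally, by \eqref{two}, $\E(V_{v_\varepsilon^u}V_{v_{\varepsilon'}^u})$ increases as $\varepsilon,\varepsilon'\searrow0$, and we have just seen that it is bounded. It therefore converges, which gives the last claim. \qed

\end{document}
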